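\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\title[Sobolev hypersurfaces of positive curvature]{Sobolev hypersurfaces of positive curvature are convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that if $u\in W^{2,n}_\loc$ on a domain in $\R^n$, $\det D^2u\geq\delta>0$, and $D^2u$ is positive definite on a set of positive measure, then $u$ is locally convex. As a consequence, a closed $W^{2,n}$ hypersurface with uniformly positive Gauss--Kronecker curvature bounds a convex body. We also prove that the index of $D^2u$ is constant if $n\leq 6$, and that for $n\geq 7$ it is constant if $u\in W^{2,3(n-2)/2}_\loc$. The exponent $n$ cannot be lowered. For $n=2$ these facts go back to \v{S}ver\'ak. In higher dimensions the gradient need not be a discrete mapping, and the planar argument breaks down.
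\end{abstract}

\maketitle

\section{Introduction}

If $u$ is a $C^2$ function on a domain $\Omega\subset\R^n$ and $\det D^2u>0$, then no eigenvalue of $D^2u$ can pass through zero. Hence the \emph{index} of $D^2u$, that is the number of its negative eigenvalues, is constant. If it is zero at one point, then $u$ is locally convex. This remark is the first step towards Hadamard's theorem that closed hypersurfaces of positive curvature are convex. It does not apply to Sobolev functions, since measurable eigenvalues can jump over zero. Nor is it enough to assume that the determinant is positive almost everywhere: for $0\neq x'\in\R^3$ and $x''\in\R^{n-3}$, the function
\begin{equation}\label{example}
u(x',x'')=(|x'|-1)^2+|x''|^2
\end{equation}
has positive Hessian determinant off the cylinder $|x'|=1$, index $0$ outside the cylinder, and index $2$ inside.

In the plane, however, a uniform lower bound for the determinant restores the classical conclusion. The following result is due to \v{S}ver\'ak \cite{Sv1}; see also \cite{LMP}.

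\begin{theorem}\label{thm:plane}
If $\Omega\subset\R^2$ is a domain, $u\in W^{2,2}_\loc(\Omega)$ and $\det D^2u\geq\delta>0$ a.e., then $u$ or $-u$ is locally convex.
\end{theorem}

The proof depends on the fact that $\nabla u$ is open and discrete \cite{IS}. \v{S}ver\'ak \cite{Sv2} conjectured that, in every dimension, the index is constant if $u\in W^{2,\infty}$ and $\det D^2u\geq\delta$. Guerra and Tione \cite{GT} proved this conjecture, and deduced it from a theorem on quasiregular gradient mappings. Such mappings are again open and discrete.

The space that corresponds to Theorem~\ref{thm:plane} is $W^{2,n}$. In this space the determinant is integrable, and its positivity makes $\nabla u$ continuous \cite{VG}. Goldstein, Haj\l{}asz and Pakzad \cite{GHP} extended this continuity theorem to mappings between manifolds. One of their aims was to study Gauss maps of Sobolev immersions in higher dimensions, as Hornung and Vel\v{c}i\'c \cite{HV} had done for surfaces of positive curvature. After continuity of the Gauss map, the next thing one needs is convexity. This leads to the following problem.

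\begin{question}\label{q}
Let $u\in W^{2,n}_\loc(\Omega)$ satisfy $\det D^2u\geq\delta>0$ a.e. Is the index of $D^2u$ constant? In particular, if $D^2u$ is positive definite on a set of positive measure, is $u$ locally convex?
\end{question}

For $u\in W^{2,p}$, the theorem of Manfredi and Villamor \cite{MV} shows that $\nabla u$ is open and discrete when $p>n(n-1)$. As far as we know, earlier methods do not reach below this range when $n\geq3$. The obstacle is real. Pogorelov's solution of $\det D^2u=1$ belongs to $W^{2,p}$ for all $p<n(n-1)/2$, and its gradient is constant on a segment. See also \cite{Zh} on the failure of openness.

Our first main result answers the second part of Question~\ref{q} in all dimensions. Throughout the paper $\Omega$ is a domain in $\R^n$, $n\geq2$.

\begin{theorem}\label{thm:convex}
Let $u\in W^{2,n}_\loc(\Omega)$ satisfy $\det D^2u\geq\delta>0$ a.e. If $D^2u$ is positive definite on a set of positive measure, or if $u$ has a strict local minimum, then $u$ is locally convex in $\Omega$.
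\end{theorem}

The second main result answers the first part for $n\leq6$. In higher dimensions it replaces the quadratic exponent $n(n-1)$ with a linear one.

\begin{theorem}\label{thm:index}
Let $u\in W^{2,p}_\loc(\Omega)$, where
$$
p=\max\Big\{n,\frac32(n-2)\Big\}.
$$
If $\det D^2u\geq\delta>0$ a.e., or if $\det D^2u\leq-\delta<0$ a.e., then the index of $D^2u$ is constant almost everywhere.
\end{theorem}

Theorem~\ref{thm:convex} is sharp for every $n$, and Theorem~\ref{thm:index} is sharp for $n\leq6$:

\begin{theorem}\label{thm:sharp}
For $1\leq p<n$ there is a nonconvex function $u\in C^1\cap W^{2,p}(B(0,1))$ such that $\det D^2u\geq1$ a.e.\ and $u(x)=|x|^2$ near the origin.
\end{theorem}

One case is left open. We do not know whether two indices other than $0$ and $n$ can coexist when $n\geq7$ and $n\leq p<\frac32(n-2)$.

We turn to hypersurfaces. Let $M$ be a smooth, closed, connected and oriented Riemannian $n$-manifold. By a \emph{$W^{2,n}$ immersion} we mean a mapping $\Phi\in W^{2,n}(M,\R^{n+1})$ such that, for some $L$, we have $L^{-1}|\xi|\leq|D\Phi(x)\xi|\leq L|\xi|$ for almost all $x$ and all $\xi$. Its Gauss map $\nu$ belongs to $W^{1,n}(M,\mathbb S^n)$. The shape operator $S$ is defined a.e.\ by $D\nu=S\circ D\Phi$, and $\det S$ is the Gauss--Kronecker curvature.

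\begin{theorem}\label{thm:hadamard}
If a $W^{2,n}$ immersion $\Phi:M\to\R^{n+1}$ satisfies $\det S\geq\delta>0$ a.e., then $\Phi$ is a homeomorphism onto the boundary of a convex body of class $C^1$.
\end{theorem}

Theorem~\ref{thm:convex} also makes the regularity theory of convex solutions of the Monge--Amp\`ere equation available without a convexity assumption. For example:

\begin{corollary}\label{cor:reg}
Let $n=3$ and let $u\in W^{2,3}_\loc(\Omega)$ solve $\det D^2u=g$ a.e., where $g$ is smooth and positive. Then either $D^2u$ has index $2$ a.e., or $u$ is smooth and locally strictly convex.
\end{corollary}

Our substitute for discreteness is the next theorem, which is not restricted to gradients. By \cite{GHP} it also applies to mappings into closed manifolds.

\begin{theorem}\label{thm:fibers}
Let $f\in W^{1,n}_\loc(\Omega,\R^n)$ satisfy $J_f\geq\delta>0$ a.e., and let $Z$ be the set of all $y$ for which $f^{-1}(y)$ is not discrete. Then
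$$
\HH^{n-1}(Z)=\HH^{n-1}(f^{-1}(Z))=0.
$$
\end{theorem}

The set $f^{-1}(Z)$ is thus too small to separate two indices. Together with Morse theory, this is enough for the index $0$. For other indices, sheets of $\nabla u$ with different indices might meet at branch points, and we need a cohomological argument. It shows that a change of the index requires many fibers of dimension at least two, as in \eqref{example}. The exponent $\frac32(n-2)$ is the one at which our estimates make such fibers negligible.

The idea of applying Morse theory to the functions $u(x)-\langle x,y\rangle$ comes from \cite{Sv2}, and its local use for the index problem comes from \cite{GT}. Push-forwards of test functions and capacity estimates of the kind used in Section~\ref{sec:fibers} are familiar from \cite{MRV,IS,HK}. Restrictions on the homology of fibers of mappings of finite distortion were studied in \cite{KO}.

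Section~\ref{sec:fibers} contains the proof of Theorem~\ref{thm:fibers}. Convexity is treated in Section~\ref{sec:convex}, general indices in Section~\ref{sec:index}, and the counterexample in Section~\ref{sec:sharp}. Auxiliary results from Morse theory and sheaf theory are collected in the Appendix.

We write $|A|$ for the Lebesgue measure of a set and for the operator norm of a matrix. The symbols $\HH^s$, $\Cp_q$ and $\dim$ stand for Hausdorff measure, $q$-capacity and topological dimension. The positive constants $c$ and $C$ may change from line to line. We always work with continuous representatives. We use repeatedly that if $\HH^{n-1}(E)=0$ and $B$ is a ball, then $B\setminus E$ is connected. Indeed, for $a,b\in B\setminus E$ and almost every $z\in B$, the segments $[a,z]$ and $[z,b]$ miss $E$.

\section{Fibers of $W^{1,n}$ mappings}\label{sec:fibers}

In this section $f\in W^{1,n}_\loc(\Omega,\R^n)$ and $J_f\geq\delta>0$ a.e. It is classical (see \cite{VG}, \cite[Chapter~5]{FG} and \cite{HK}) that $f$ is continuous and differentiable a.e., maps null sets to null sets, and satisfies the area formula
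$$
\int_\Omega\varphi J_f=\int_{\R^n}f_*\varphi,
\qquad\text{where}\quad f_*\varphi(y)=\sum_{x\in f^{-1}(y)}\varphi(x).
$$
In particular, preimages of null sets are null. The identity $(\dv W)(f)J_f=\dv\big(\adj Df\;W(f)\big)$, applied to test vector fields $W$, gives
\begin{equation}\label{push}
\nabla(f_*\varphi)=f_*\big((Df)^{-T}\nabla\varphi\big)
\end{equation}
in the sense of distributions, for every continuous $\varphi\in W^{1,n}$ with compact support. If $f:U\to V$ is proper, then \eqref{push} holds in $V$ for all continuous $\varphi\in W^{1,n}(U)$, with the sums taken over points of $U$.

We call $y$ a \emph{regular value} if $f$ is differentiable, with positive Jacobian, at every point of $f^{-1}(y)$. We call $x$ a \emph{regular point} if $f(x)$ is a regular value. Almost all values and almost all points are regular. The fiber of a regular value is discrete. If $U\Subset\Omega$ is open and $y\notin f(\partial U)$ is regular, then $\deg(f,U,y)$ is the number of points of $U\cap f^{-1}(y)$.

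\begin{lemma}\label{lem:comp}
If $U\Subset\Omega$ is open and $y\notin f(\partial U)$, then $U\cap f^{-1}(y)$ has at most $\deg(f,U,y)$ components. A fiber that contains no nontrivial continuum is discrete.
\end{lemma}

\begin{proof}
Suppose there are at least $m$ components. Then there are disjoint open sets $U_1,\dots,U_m\subset U$ that meet the fiber and whose boundaries miss it. Each $U_i$ contains regular points with values arbitrarily close to $y$, so $\deg(f,U_i,y)\geq1$. Thus regular values near $y$ have at least $m$ preimages in $U$, which proves the first claim. If a fiber contains no nontrivial continuum, then each of its points has a neighborhood $U\Subset\Omega$ whose boundary misses the fiber. By the first claim, $U$ contains only finitely many points of the fiber.
\end{proof}

The next lemma bounds the set of values with large fibers, as long as the multiplicity is bounded on average.

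\begin{lemma}\label{lem:slices}
Assume also that $f\in W^{1,p}_\loc$, $p\geq n$. Let $G\Subset\Omega$ be open and let $1\leq j\leq n-1$. Let $Z_j$ be the set of all $y$ such that $G\cap f^{-1}(y)$ contains a compact set of dimension at least $j$ and
$$
|G\cap f^{-1}(B(y,\rho))|=O(\rho^n)\quad\text{as }\rho\to0.
$$
If $0\leq s<n$ and $s\geq n-\frac{pj}{n-j}$, then $\HH^s(Z_j)=0$.
\end{lemma}

\begin{proof}
Let $y\in Z_j$ and let $K\subset G\cap f^{-1}(y)$ be compact, with $\dim K\geq j$. The projection $P$ of $K$ onto some coordinate $j$-plane has positive measure. Otherwise $K$ would miss the $(n-j)$-skeleton of almost every translate of any cubical grid. It could then be moved by arbitrarily small mappings into $(j-1)$-dimensional complexes, which would give $\dim K\leq j-1$.

Choose $\eta\in C_c^\infty(G)$ with $0\leq\eta\leq1$ and $\eta=1$ on $K$. Put $v=\eta\,(1-|f-y|/\rho)_+$. For $z\in P$, consider the restriction of $v$ to the $(n-j)$-plane over $z$. Let $a(z)$ be the measure of the set where this restriction is positive, and let $e(z)$ be the integral of $|\nabla v|^p$ over the plane. The restriction is continuous, has compact support and attains the value $1$. Since $p>n-j$, Morrey's inequality gives, for almost all $z\in P$,
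$$
1\leq C\,a(z)^{1-\theta}e(z)^\theta,\qquad \theta=\frac{n-j}{p}.
$$
We integrate over $P$ and use H\"older's inequality:
$$
|P|\leq C\,|\{v>0\}|^{1-\theta}\Big(\int|\nabla v|^p\Big)^\theta
\leq C\rho^{n(1-\theta)}\Big(\rho^n+\rho^{-p}\int_{B(y,\rho)}h\Big)^\theta .
$$
Here $h=f_*(\chi_G|Df|^p/J_f)\in L^1(\R^n)$. Hence, for small $\rho$,
$$
\int_{B(y,\rho)}h\geq c\,\rho^{\,n-pj/(n-j)}\geq c\rho^s,
$$
where $c>0$ depends on $y$. For an integrable function, the set of points with this property has $\HH^s$ measure zero \cite[Section~2.4]{EG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
If $n=2$, then $f$ has integrable distortion and $Z$ is empty by \cite{IS}. Let $n\geq3$ and put $q=n/(n-1)$, so that $1<q<n$. For a closed ball $\overline B\subset\Omega$ and $\eps>0$, let $Z(B,\eps)$ be the set of all $y$ such that $\overline B\cap f^{-1}(y)$ contains a continuum of diameter at least $\eps$. This set is compact. By Lemma~\ref{lem:comp}, $Z$ is a countable union of such sets. We will prove that
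\begin{itemize}
\item[(i)] $\Cp_q Z(B,\eps)=0$;
\item[(ii)] if $E$ is compact and $\Cp_qE=0$, then $\HH^{n-1}(f^{-1}(E))=0$.
\end{itemize}
Sets of zero $q$-capacity are $\HH^{n-1}$-null, so the theorem will follow. The properties of capacity that we use can be found in \cite[Sections~4.7, 4.8 and~5.6]{EG}.

Fix an open set $G\Subset\Omega$ and $\eta\in C_c^\infty(\Omega)$ with $0\leq\eta\leq1$ and $\eta=1$ on $G$. Define
$$
m=f_*(\eta^q),\qquad g=\Big(f_*\big(|\nabla\eta|^q|(Df)^{-1}|^q\big)\Big)^{1/q}.
$$
Since $|(Df)^{-1}|\leq|Df|^{n-1}/J_f$, we have
$$
\int_{\R^n}g^q\leq\delta^{1-q}\int_\Omega|\nabla\eta|^q|Df|^n<\infty .
$$
Formula \eqref{push}, H\"older's inequality for sums and the identity $(q-1)n=q$ give
\begin{equation}\label{gradm}
|\nabla m|\leq q\,m^{1/n}g .
\end{equation}
Consequently $m^{1/q}\in W^{1,q}(\R^n)$. Also, for every Borel function $\psi\geq0$,
\begin{equation}\label{change}
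\int_G\psi\circ f\leq\delta^{-1}\int_{\R^n}\psi\,m .
\end{equation}

To prove (i), take $G\supset\overline B$. Outside a set of zero $q$-capacity, every point $y$ is an $L^q$-Lebesgue point of $m^{1/q}$. At such a point \eqref{change} gives $|G\cap f^{-1}(B(y,\rho))|=O(\rho^n)$. By Lemma~\ref{lem:slices} with $p=n$ and $j=1$, the points of $Z(B,\eps)$ with this property form an $\HH^{n-q}$-null set. Such a set has zero $q$-capacity, and (i) follows.

The difficulty in (ii) is that the weight $m$ may be unbounded. We will construct Lipschitz functions $0\leq\phi\leq1$, equal to $1$ on $E$, for which
\begin{equation}\label{small}
\int\phi\,m+\int|\nabla\phi|^q\,m
\end{equation}
is arbitrarily small. Let $\kappa_\rho$ be a standard mollifier, supported in $\overline{B(0,\rho)}$, with $\kappa_\rho\geq c\rho^{-n}$ on $B(0,\rho/2)$. Put $m_\rho=m*\kappa_\rho$ and $w_\rho=m_\rho^{1/q}$. By \eqref{gradm} and H\"older's inequality, $|\nabla w_\rho|^q\leq g^q*\kappa_\rho$ where $m_\rho>0$. For $T>0$, the Lipschitz function $\vartheta=\min\{1,(w_\rho/T-1)_+\}$ therefore satisfies
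$$
|\nabla\vartheta|^q\leq 2^q\,\frac{g^q*\kappa_\rho}{m_\rho}\,\chi_{\{m_\rho>T^q\}} .
$$
Divide $\R^n$ into cubes $Q$ of diameter $\rho/2$, and let $Q^*$ be the $\rho$-neighborhood of $Q$. On $Q$ we have $m_\rho\geq c\rho^{-n}\int_Qm$ and $g^q*\kappa_\rho\leq C\rho^{-n}\int_{Q^*}g^q$. Hence
$$
\int_Q|\nabla\vartheta|^q\,m\leq C\int_{Q^*}g^q .
$$
Only the cubes that meet $\{m_\rho>T^q\}$ contribute. Each of them satisfies $\int_{Q^*}m\geq cT^q\rho^n$. The sets $Q^*$ have bounded overlap, so the contributing ones cover a set of measure at most $CT^{-q}\|m\|_1$. Since $g^q$ and $m$ are integrable, both $\int|\nabla\vartheta|^qm$ and $\int\vartheta m$ tend to zero as $T\to\infty$, uniformly in $\rho$.

Fix a large $T$. Since $\Cp_qE=0$, there is a compactly supported Lipschitz function $0\leq\zeta\leq1$, equal to $1$ on $E$, with $\|\nabla\zeta\|_q$ as small as we wish. By the Sobolev inequality, $\int\zeta m$ is then small as well. Put $\phi=\max\{\vartheta,\zeta\}$. We have $\phi=1$ on $\{w_\rho\geq2T\}$, so
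$$
|\nabla\phi|\leq|\nabla\vartheta|+|\nabla\zeta|\,\chi_{\{w_\rho<2T\}}\quad\text{a.e.}
$$
As $m_\rho\to m$ a.e., Fatou's lemma gives
$$
\limsup_{\rho\to0}\int_{\{w_\rho<2T\}}|\nabla\zeta|^q\,m\leq(2T)^q\int|\nabla\zeta|^q .
$$
Choosing first $T$, then $\zeta$, and then $\rho$, we make \eqref{small} arbitrarily small.

The function $\phi\circ f$ is continuous and equals $1$ on $f^{-1}(E)$. By \eqref{change},
$$
\int_G|\nabla(\phi\circ f)|\leq\|Df\|_{L^n(G)}\Big(\delta^{-1}\int|\nabla\phi|^q\,m\Big)^{1/q},
$$
and $\int_G\phi\circ f\leq\delta^{-1}\int\phi m$. Thus every compact subset of $G\cap f^{-1}(E)$ has zero $1$-capacity, and hence zero $\HH^{n-1}$ measure. Since $G$ was arbitrary, (ii) follows.
\end{proof}

\section{Convex functions and convex hypersurfaces}\label{sec:convex}

From now on $f=\nabla u$ and $u_y(x)=u(x)-\langle x,y\rangle$. The function $u$ is of class $C^1$, and $f^{-1}(y)$ is the critical set of $u_y$. At a regular point $f$ has an invertible symmetric derivative, so the point has a well defined index. All these indices have the same parity, determined by the sign of the determinant. Thus Lemmas~\ref{lem:smooth} and~\ref{lem:morse} of the Appendix apply to the functions $u_y$.

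We show first how Theorem~\ref{thm:convex} follows from a local statement. Let $E_0$ be the set of regular points of index $0$.

\begin{proposition}\label{prop:local}
Let $u\in W^{2,n}_\loc(\Omega)$ and $\det D^2u\geq\delta>0$ a.e. If $x_0\in\Omega\cap\overline{E_0}$ is an isolated point of its fiber, then $D^2u$ is positive definite a.e.\ in a neighborhood of $x_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Either assumption implies that $E_0\neq\varnothing$. This is clear for the first one. If $u$ has a strict local minimum, then $u_y$ has a local minimum for every small regular value $y$, and that minimum belongs to $E_0$.

Let $C$ be the largest open set on which $D^2u$ is positive definite a.e. By Proposition~\ref{prop:local}, $E_0\subset C$, so $C\neq\varnothing$. Moreover, $E_0$ is dense in $C$. The proposition therefore shows that no point of $\Omega\cap\partial C$ is isolated in its fiber. By Theorem~\ref{thm:fibers}, $\HH^{n-1}(\Omega\cap\partial C)=0$. Hence $\Omega\setminus\partial C$ is connected, and so it equals $C$. Thus $D^2u$ is positive definite a.e.\ in $\Omega$, and $u$ is locally convex.
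\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $y_0=f(x_0)$. Apply Lemma~\ref{lem:morse} to $v=u_{y_0}$ and $K=\{x_0\}$, with a small ball $O$ centered at $x_0$. Take $z_i\in E_0$ with $z_i\to x_0$, and put $y_i=f(z_i)$. By Lemmas~\ref{lem:smooth} and~\ref{lem:morse}(b), for large $i$ the point $z_i$ minimizes $u_{y_i}$ over a ball $B(x_0,r)$ that does not depend on $i$. Letting $i\to\infty$, we see that $x_0$ is a local minimum of $u_{y_0}$.

If an isolated critical point of a $C^1$ function is a local minimum, then the gradient has local degree $1$ there \cite{Am}. Hence every regular value $y$ near $y_0$ has exactly one preimage in $O$. By Lemmas~\ref{lem:smooth} and~\ref{lem:morse}(a), this preimage has the same index as $z_i$, namely $0$. Thus all regular points near $x_0$ belong to $E_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hadamard}]
With the usual orientation of $\nu$, its Jacobian equals $\det S$ times the volume density of $\Phi$. It is therefore positive a.e. The main theorem of \cite{GHP} states that a $W^{1,n}$ mapping of finite distortion into a closed oriented $n$-manifold is continuous. Hence $\nu$ is continuous.

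Fix $x_0\in M$ and rotate $\R^{n+1}$ so that $\nu(x_0)=-e_{n+1}$. Let $\pi$ be the projection onto $\R^n$. Near $x_0$, the singular values of $D(\pi\circ\Phi)$ are bounded above and away from zero, and the Jacobian has constant sign. Thus, in a suitably oriented chart, $\pi\circ\Phi$ is a mapping of bounded length distortion of class $W^{2,2}$. Heinonen and Kilpel\"ainen \cite{HeK} proved that such mappings are local homeomorphisms, and so $\pi\circ\Phi$ is locally bi-Lipschitz.

It follows that $\Phi$ maps a neighborhood of $x_0$ homeomorphically onto the graph of a Lipschitz function $u$ on a ball. On this graph $\nu=(\nabla u,-1)/\sqrt{1+|\nabla u|^2}$. Therefore $u\in C^1\cap W^{2,n}$ and
$$
\det D^2u=(1+|\nabla u|^2)^{(n+2)/2}\det S\geq\delta .
$$
Also, $S$ is positive definite exactly where $D^2u$ is.

Now let $x_0$ be a point at which $|\Phi|$ is maximal. Then $u$ has a strict local minimum or a strict local maximum there. In the second case $D^2u$ is negative definite at some regular point, so $n$ is even. We may then reverse the orientation of $M$, which does not change $\det S$ and gives the first case. By Theorem~\ref{thm:convex}, the set of points near which $S$ is positive definite a.e.\ is nonempty and closed. It is also open, so it equals $M$.

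Thus $\Phi$ is a locally convex topological immersion of a closed connected manifold of dimension $n\geq2$, and it is strictly convex at $x_0$. By van Heijenoort's theorem \cite{vH}, such an immersion is a homeomorphism onto the boundary of a convex body.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reg}]
The only possible indices are $0$ and $2$. If $0$ occurs on a set of positive measure, then $u$ is locally convex by Theorem~\ref{thm:convex}, applied on relatively compact subdomains. By the area formula, $u$ is an Alexandrov solution on every ball in $\Omega$. Collins and Mooney \cite{CM} proved that convex solutions of $\det D^2u\geq\delta$ of class $W^{2,n(n-1)/2}$ are strictly convex, and $n(n-1)/2=3$ here. Strictly convex Alexandrov solutions with a smooth positive right hand side are smooth, by Caffarelli's theory \cite{Fi}.
\end{proof}

\section{Hessians of arbitrary index}\label{sec:index}

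In this section $u$ satisfies the assumptions of Theorem~\ref{thm:index}. If the determinant is negative, we apply the results of Section~\ref{sec:fibers} to the composition of $f$ with a reflection. This does not affect the fibers or formula \eqref{push}. The theorem reduces to the case of a proper mapping.

\begin{proposition}\label{prop:proper}
Let $V$ be an open ball and let $U\Subset\Omega$ be a component of $f^{-1}(V)$. Then all regular points of $U$ have the same index.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
It suffices to consider a ball $B$, of radius $r$, with $\overline{2B}\subset\Omega$. Let $Z(2B,r)$ be the compact set of values whose fiber in $\overline{2B}$ contains a continuum of diameter at least $r$. By Theorem~\ref{thm:fibers}, the open set $D=B\setminus f^{-1}(Z(2B,r))$ is connected and has full measure in $B$.

If $x_0\in D$, then the component of $\overline{2B}\cap f^{-1}(f(x_0))$ through $x_0$ lies in $2B$. Hence, for a small ball $V$ centered at $f(x_0)$, the component of $f^{-1}(V)$ through $x_0$ is relatively compact in $2B$. By Proposition~\ref{prop:proper}, the index is a.e.\ constant near every point of $D$. It is therefore a.e.\ constant in $B$.
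\end{proof}

In the rest of this section we prove Proposition~\ref{prop:proper}. We regard $f$ as a proper mapping $U\to V$, and all fibers are taken in $U$. There is an integer $d$ such that every regular value in $V$ has exactly $d$ preimages. By Lemma~\ref{lem:comp}, every fiber has at most $d$ components. Let $Z$ be as in Theorem~\ref{thm:fibers} and put $Y=V\setminus Z$. The fibers over $Y$ are finite, and $V'\cap Y$ is connected for every ball $V'\subset V$.

A $C^1$ function need not be constant on a connected critical set, but here it is.

\begin{lemma}\label{lem:sard}
For every $y\in V$, the function $u_y$ is constant on each component of $f^{-1}(y)$.
\end{lemma}

\begin{proof}
Let $\ell(x)=u(x)-\langle x,f(x)\rangle$, so that $\ell=u_y$ on $f^{-1}(y)$. The function $\ell$ is continuous, belongs to $W^{1,n}(U)$, and satisfies $\nabla\ell=-(Df)^Tx$. By \eqref{push},
$$
\nabla f_*(\ell^i)=-i\,f_*(\ell^{i-1}x)\in L^\infty(V),\qquad i=1,\dots,d.
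$$
Thus the power sums $f_*(\ell^i)$ agree a.e.\ with Lipschitz functions. By Newton's identities, there is a monic polynomial $P_y$ of degree $d$, depending continuously on $y\in V$, such that $P_y(t)=\prod_{x\in f^{-1}(y)}(t-\ell(x))$ for almost all $y$. Then $P_{f(x)}(\ell(x))=0$ for almost all $x\in U$, and by continuity for all $x\in U$. Hence $\ell$ takes at most $d$ values on each fiber.
\end{proof}

Fix an index $k$. Suppose that $x$ is isolated in its fiber. By Lemmas~\ref{lem:smooth} and~\ref{lem:morse}(a), all regular values close to $f(x)$ have the same number $n_k(x)$ of preimages of index $k$ near $x$. If $x$ is regular, then $n_k(x)=1$ when its index is $k$, and $n_k(x)=0$ otherwise.

Let $V'\subset V$ be open, and let $a$ be a continuous function on $f^{-1}(V')$ with values in $\R$ or in $\R/\Z$. Define
$$
\tr_k a(y)=\sum_{x\in f^{-1}(y)}n_k(x)\,a(x),\qquad y\in V'\cap Y .
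$$
This function is continuous on $V'\cap Y$. Indeed, if $y'\in Y$ is close to $y\in Y$, then the fiber of $y'$ is close to that of $y$. Moreover, the sum of $n_k(x')$ over its points $x'$ near $x\in f^{-1}(y)$ equals $n_k(x)$, as one sees by passing to a regular value close to $y'$.

The next lemma says that the points of index $k$ have total winding number zero around any loop contained in a fiber. It is the reason why one-dimensional fibers are harmless.

\begin{lemma}\label{lem:lift}
If $a$ takes values in $\R/\Z$, then every $y_0\in V'$ has a neighborhood $V''$ such that $\tr_ka$ lifts to a continuous function $V''\cap Y\to\R$.
\end{lemma}

\begin{proof}
Surround the components of $f^{-1}(y_0)$ by small disjoint neighborhoods. They contain all nearby fibers, so it suffices to lift the contribution of one component $K$ with its neighborhood $O$. By Lemma~\ref{lem:sard}, we can apply Lemma~\ref{lem:morse} to $v=u_{y_0}$ and $K$. Fix an admissible function $w_*$ within $\gamma$ of $v$. For $y\in Y$ near $y_0$, put
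$$
\sigma(y)=\lim_{w\to u_y}\lambda(w_*,w).
$$
The limit is taken over admissible functions $w$ that tend to $u_y$ in $C^1(\overline O)$. Such functions exist, by Lemma~\ref{lem:smooth} applied to regular values tending to $y$.

The function $u_y$ has finitely many critical points in $\overline O$. By Lemma~\ref{lem:morse}(c), $\lambda(w_*,w')-\lambda(w_*,w)=\lambda(w,w')$ is small whenever $w$ and $w'$ are close to $u_y$. Hence the limit exists, and $\sigma$ is continuous. As $w\to u_y$, the critical points of $w$ of index $k$ converge to the points $x\in O\cap f^{-1}(y)$, with multiplicities $n_k(x)$. Therefore, modulo $\Z$ and up to an additive constant, $\sigma(y)$ equals $\sum_{x\in O\cap f^{-1}(y)}n_k(x)a(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
We use standard sheaf theory; see \cite{Br} and \cite[Chapters~II and~III]{KS}. Let $\mathcal C$ and $\mathcal T$ be the sheaves of continuous functions on $U$ with values in $\R$ and in $\R/\Z$. Consider the complex of sheaves on $V$
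$$
\mathcal K=[\,f_*\mathcal C\longrightarrow f_*\mathcal T\,],
$$
placed in degrees $0$ and $1$. The sequence $0\to\Z\to\mathcal C\to\mathcal T\to0$ is exact and $\mathcal C$ is soft. Hence the natural morphism $\mathcal K\to Rf_*\Z$ induces isomorphisms of the cohomology sheaves in degrees $0$ and $1$. The cohomology sheaves of its cone are $R^jf_*\Z$, $j\geq2$.

Since $f$ is proper, the stalk of $R^jf_*\Z$ at $y$ is the \v{C}ech cohomology group $\check H^j(f^{-1}(y);\Z)$. It vanishes unless $\dim f^{-1}(y)\geq j$. The area formula gives $|f^{-1}(B(y,\rho))|\leq d\,\delta^{-1}|B(y,\rho)|$ for small $\rho$. For $2\leq j\leq n-1$ we have
$$
p\geq\frac32(n-2)\geq\frac{j+1}{j}(n-j),
\qquad\text{that is}\qquad n-\frac{pj}{n-j}\leq n-j-1 .
$$
By Lemma~\ref{lem:slices} with $G=U$, the stalks of $R^jf_*\Z$ vanish outside an $\HH^{n-j-1}$-null set. Lemma~\ref{lem:sheaf} now yields
$$
H_c^{n-j-1}(V;R^jf_*\Z)=0,\qquad 2\leq j\leq n-1 .
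$$
Thus the compactly supported hypercohomology of the cone vanishes in degree $n-1$. Consequently the homomorphism
$$
e:\mathbb H_c^n(V;\mathcal K)\longrightarrow H_c^n(U;\Z)=\Z
$$
is injective.

Next we construct a second homomorphism. Let $\mathcal A$ be the sheaf on $V$ whose sections over $V'$ are the continuous functions $V'\cap Y\to\R$. Its subsheaf of integer valued functions is the constant sheaf $\Z$, because balls meet $Y$ in nonempty connected sets. The sections of $\mathcal A/\Z$ over $V'$ are those continuous functions $V'\cap Y\to\R/\Z$ that lift to $\R$ near every point of $V'$. By Lemma~\ref{lem:lift}, $\tr_k$ is a morphism of complexes
$$
\mathcal K\longrightarrow[\,\mathcal A\longrightarrow\mathcal A/\Z\,].
$$
The complex on the right is a resolution of $\Z$. We obtain a homomorphism
$$
\tau_k:\mathbb H_c^n(V;\mathcal K)\longrightarrow H_c^n(V;\Z)=\Z .
$$

Let $x\in U$ be a regular point. Choose a ball $V'$ centered at $f(x)$, so small that the component $U'$ of $f^{-1}(V')$ through $x$ contains no other point of the fiber of $f(x)$. The characteristic function of $U'$ defines a morphism $\Z_{V'}\to f_*\Z\to\mathcal K$, where $\Z_{V'}$ is the constant sheaf on $V'$ extended by zero. Let $\xi_x\in\mathbb H^n_c(V;\mathcal K)$ be the image of the positive generator of $H_c^n(V';\Z)$.

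Then $e(\xi_x)$ is the degree of $f:U'\to V'$. This degree is the sign of $\det D^2u$, and it does not depend on $x$. Since $e$ is injective, all classes $\xi_x$ are equal. On the other hand, $\tr_k\chi_{U'}$ is the constant $n_k(x)$, so $\tau_k(\xi_x)=n_k(x)$. Hence $n_k(x)$ is the same for all regular points $x\in U$. As $k$ was arbitrary, these points all have the same index.
\end{proof}

\section{$W^{2,p}$ functions with $p<n$}\label{sec:sharp}

Here we prove Theorem~\ref{thm:sharp}. The construction is a variant of Faraco's staircase laminates \cite{Fa}. Related examples can be found in \cite{KRW,LM}.

We claim that there is $C=C(n,p)$ with the following property. For every symmetric matrix $A$ and every cube $Q$, there is $\phi\in C_c^\infty(Q)$, with arbitrarily small $C^1$ norm, such that $|D^2\phi|\leq C(1+|A|)$ and
\begin{equation}\label{step}
\int_{Q\cap\{\det(A+D^2\phi)\leq2\}}(1+|A+D^2\phi|)^p\leq\frac14(1+|A|)^p|Q| .
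\end{equation}

After filling most of $Q$ with small rotated cubes, we may assume that $A$ is diagonal. We split matrices into convex combinations, changing one diagonal entry at a time. Put $t=2(1+|A|)$. First split each entry of $A$ into $t$ and $-t$. The resulting matrices with positive determinant have determinant at least $4$, and we keep them.

Suppose that a matrix has negative determinant and entries $\pm\tau$, where $\tau\geq2$. Split its entries, one after another, by the rule
$$
\pm\tau=\tfrac12\big(\pm(2\tau+2)\big)+\tfrac12(\mp2).
$$
Whenever the second term is chosen, the determinant becomes at least $4$, and we keep that matrix. After $n$ splittings, a fraction $2^{-n}$ of the mass is left. It is carried by a matrix with negative determinant and entries $\pm(2\tau+2)$. After $m$ such rounds, the mass that is left is at most $2^{-nm}$, and the entries are at most $2^m(t+2)$ in absolute value. Since $p<n$, we can fix $m=m(n,p)$ so that this part contributes at most $\frac18(1+|A|)^p$ to the mean value of $(1+|\cdot|)^p$.

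A splitting of the $i$th entry is realized, on any cube, by adding $\chi(x)N^{-2}\psi(Nx_i)$. Here $\chi$ is a cut-off function, $N$ is large, and $\psi$ is smooth and periodic, with $\psi''$ taking the two required values outside a set of small measure. The Hessian is then as close as we wish to the two required matrices, in nearly the required proportions, outside a set of arbitrarily small measure. On that set it is bounded by $C(1+|A|)$. Performing the finitely many splittings on smaller and smaller cubes proves the claim.

Let $u_0$ be a smooth nonconvex function on $\overline{B(0,1)}$ that equals $|x|^2$ on $B(0,1/2)$. Given a smooth $u_i$, put
$$
F_i=\{\det D^2u_i\leq1\},\qquad I_i=\int_{F_i}(1+|D^2u_i|)^p .
$$
If $I_i=0$, let $u_{i+1}=u_i$. Otherwise take a fine grid, and on each of its cubes that meets $F_i$ and lies in $B(0,1)$, add to $u_i$ the function given by the claim for the Hessian at the center. As the mesh tends to zero, the union of these cubes converges in measure to the compact set $F_i$, and the oscillation of $D^2u_i$ on them tends to zero. Hence \eqref{step} gives a smooth function $u_{i+1}$ with
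$$
I_{i+1}\leq\tfrac12I_i,\qquad \int|D^2u_{i+1}-D^2u_i|^p\leq CI_i .
$$

Choose the meshes and the $C^1$ norms of the perturbations to have small sums. Then $u_i$ converges in $C^1\cap W^{2,p}$ to a nonconvex function $u$ that equals $|x|^2$ on $B(0,1/4)$. Since $|F_i|\leq I_i\to0$, we have $\det D^2u\geq1$ a.e. This proves Theorem~\ref{thm:sharp}.

\section{Appendix}

\subsection{Local Morse homology}

Fix a parity. We call a smooth function \emph{admissible} if all its critical points are nondegenerate and have indices of this parity.

\begin{lemma}\label{lem:smooth}
Let $O$ be a bounded open set and let $v$ be $C^1$ near $\overline O$, with no critical points on $\partial O$. Suppose that at each critical point in $O$ the gradient $\nabla v$ is differentiable, with an invertible derivative whose index has the given parity. Then $v$ is a limit in $C^1(\overline O)$ of admissible functions that have the same critical points, with the same indices.
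\end{lemma}

\begin{proof}
There are finitely many critical points. Near each of them, say $z$, write $v=P+h$, where $P$ is the second order Taylor polynomial. Then $h=o(|x-z|^2)$ and $\nabla h=o(|x-z|)$. Replace $h$ with $\big(1-\chi((x-z)/\sigma)\big)h$, where $\chi$ is a cut-off function equal to $1$ near the origin. For small $\sigma$ this is a small change in $C^1$, and it creates no critical points because $|\nabla P|\geq c|x-z|$. Now mollify with a radial kernel. Near the critical points this only adds constants. Away from them the gradient stays bounded away from zero.
\end{proof}

Let $v$ be a $C^1$ function, and let $K$ be a compact set of critical points on which $v$ is constant. Denote by $O_t$ the open $t$-neighborhood of $K$, and put $O=O_{2R}$. Assume that $v$ is defined near $\overline O$ and has no critical points in $\overline O\setminus K$.

\begin{lemma}\label{lem:morse}
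There are $r\in(0,R)$ and $\gamma>0$ such that the following statements hold for all admissible functions $w,w',w''$ within distance $\gamma$ of $v$ in $C^1(\overline O)$.
\begin{itemize}
\item[(a)] The functions $w$ and $w'$ have the same number of critical points of each index.
\item[(b)] If $K=\{x_0\}$ and the indices are even, then every local minimum of $w$ in $O$ minimizes $w$ over $B(x_0,r)$.
\item[(c)] Given $k$ and a continuous function $a:\overline O\to\R/\Z$, there are real numbers $\lambda(w,w')$ such that $\lambda(w,w'')=\lambda(w,w')+\lambda(w',w'')$ and
$$
\lambda(w,w')\equiv\sum_{z'}a(z')-\sum_za(z)\pmod\Z .
$$
Here $z$ and $z'$ run over the critical points of index $k$ of $w$ and $w'$. If $v_1$ is a $C^1$ function with $\|v_1-v\|_{C^1(\overline O)}<\gamma$ that has finitely many critical points, then $\lambda(w,w')\to0$ as $w,w'\to v_1$ in $C^1(\overline O)$.
\end{itemize}
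\end{lemma}

\begin{proof}
We may assume that $v=0$ on $K$. Fix $b>0$ with $|\nabla v|\geq2b$ on $\overline O\setminus O_R$. Choose $r$ so that $|v|\leq bR/20$ on $O_r$. Choose $\gamma\leq\min\{b,bR/20\}$ smaller than the minimum of $|\nabla v|$ on $\overline O\setminus O_r$. If $w$ is within $\gamma$ of $v$, then its critical points lie in $O_r$, and
$$
|w|<bR/10\ \text{ on }O_r,\qquad |\nabla w|\geq b\ \text{ on }\overline O\setminus O_R .
$$

We use Morse homology and its continuation maps \cite{Sch,AD}. For this purpose gradients are taken with respect to generic metrics, which we keep close to the Euclidean one. The continuation map from $w$ to $w'$ counts solutions $x:\R\to\overline O$ of $\dot x=-\nabla w_s(x)$, where $w_s$ moves monotonically along the segment from $w$ to $w'$. A solution that runs from $z$ to $z'$ satisfies
\begin{equation}\label{energy}
\frac12\int_\R|\nabla w_s(x)|\,|\dot x|\,ds\leq w(z)-w'(z')+\|w-w'\|_\infty .
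\end{equation}
The right hand side is at most $3bR/10$. For a curve that joins $O_r$ to $\partial O$, the left hand side is at least $bR/2$. Hence no solution reaches $\partial O$. The same is true for gradient lines between critical points. It is also true for the homotopies used to compose continuation maps, where the last term in \eqref{energy} is replaced by at most $4\gamma$. Thus the usual compactness and gluing arguments apply inside $O$.

We take coefficients in the group ring $\Lambda=\mathbb F_2[\R]$, whose elements are finite sums of monomials $t^\mu$, $\mu\in\R$. Each trajectory is counted with the weight $t^\mu$, where $\mu$ is the increment of a real lift of $a$ along it. For (a) we may take $a=0$. Since all indices have the same parity, the Morse differential vanishes. The continuation map in degree $k$ is therefore an isomorphism $\Psi(w,w')$ between the free $\Lambda$-modules generated by the critical points of index $k$. Moreover, $\Psi(w,w'')=\Psi(w',w'')\Psi(w,w')$. This proves (a).

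The units of $\Lambda$ are the monomials. Hence we can define $\lambda$ by
$$
\det\Psi(w,w')=t^{\lambda(w,w')} ,
$$
and $\lambda$ is additive. A term in the expansion of the determinant is given by a bijection between the critical points of index $k$ of $w$ and of $w'$, together with a trajectory for each pair. Its exponent is the sum of the increments of $a$ along these trajectories. One of these exponents is $\lambda(w,w')$, which gives the congruence in (c).

Let $x_1,\dots,x_m$ be the critical points of $v_1$, and let $\eps>0$. Surround them by disjoint balls $B_l\subset O$, on each of which a real lift of $a$ has oscillation less than $\eps$. Let $w$ and $w'$ be very close to $v_1$. Their critical points are then close to the points $x_l$. By (a), applied to $v_1$ and $\{x_l\}$, they have the same number of critical points of index $k$ near each $x_l$.

Suppose that a trajectory starts near $x_l$ and leaves $B_l$. Then the left hand side of \eqref{energy} is bounded below by a positive constant independent of $w$ and $w'$. So the trajectory ends near a point $x_{l'}$ with $v_1(x_{l'})<v_1(x_l)$. In any term of the determinant, however, the sum of the numbers $v_1(x_l)$ over the starting points equals the corresponding sum over the end points. Hence none of its trajectories leaves its ball. It follows that $|\lambda(w,w')|\leq N\eps$, where $N$ is the number of critical points of index $k$. This completes the proof of (c).

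For (b), consider the Euclidean gradient flow $\dot x=-\nabla w(x)$, started in $B(x_0,r)$. A trajectory cannot reach $\partial O$ while $w\geq-bR/5$. Hence either $w$ drops below $-bR/5$ along it, or it converges to a critical point. The starting points of the first kind form an open set. So do the starting points attracted to any given local minimum, and all these open sets are disjoint. The remaining points lie on the stable manifolds of critical points of index at least $2$, and thus form an $\HH^{n-1}$-null set. Its complement in $B(x_0,r)$ is connected and dense, so it lies in just one of the open sets. If $z$ is a local minimum, this must be the set attracted to $z$. Therefore $w\geq w(z)$ on $B(x_0,r)$.
\end{proof}

\subsection{Sheaves supported on small sets}

\begin{lemma}\label{lem:sheaf}
Let $\mathcal G$ be a sheaf of abelian groups on an open set $V\subset\R^n$, and let $s\geq0$ be an integer. If the stalks of $\mathcal G$ vanish outside a set $E$ with $\HH^s(E)=0$, then $H_c^s(V;\mathcal G)=0$.
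\end{lemma}

\begin{proof}
Suppose first that $\mathcal G$ is generated by one section over an open set. The support $L$ of this section is a locally closed subset of $E$, and $\mathcal G$ is the extension by zero of its restriction to $L$. Szpilrajn's theorem \cite[Chapter~VII]{HW} gives $\dim L\leq s-1$. Hence $H^s_c(V;\mathcal G)=H_c^s(L;\mathcal G|_L)=0$.

A sheaf generated by finitely many sections has a finite filtration whose quotients are of this form, so the claim follows for it from the long exact sequence. Finally, every sheaf is the direct limit of its finitely generated subsheaves, and compactly supported cohomology commutes with direct limits \cite{Br}.
\end{proof}

\end{document}
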